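# Solving Two-Sparse Linear and Convex Programs in Almost-Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a linear program with $m$ constraints, each involving at most two variables, can be solved to accuracy $\epsilon$ in time $m^{1+o(1)}\log^{O(1)}(U/\epsilon)$, where $U$ bounds the data and an optimal solution. The same bound holds for the dual problem, minimum cost generalized flow. Up to logarithmic factors, this improves on the $m\sqrt n$ bound of Lee and Sidford for lossy flows on $n$ vertices, and on the $m+n^{3/2}$ bound of Jiang, Kapralov, Li and Sidford.

The result extends beyond linear programs. Any sum of Lipschitz convex functions of two variables, given by evaluation oracles, can be minimized over a box to high accuracy in almost-linear time. The sum may also contain convex submodular terms in any bounded number of variables.

Our algorithms are deterministic reductions to polylogarithmically many ordinary minimum cost flow problems. In particular, for polynomially bounded data and inverse polynomial accuracy, two-sparse linear programs can be solved with polynomial work in polylogarithmic depth.

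## 1 Introduction

For $A\in\mathbb R^{m\times n}$, $b\in\mathbb R^m$ and $c\in\mathbb R^n$, consider the linear program

$$\min_{x\in\mathbb R^n:\ Ax\ge b} c^Tx. \tag{1.1}$$

Lee and Sidford [16] reduced (1.1) to $\widetilde O(\sqrt{\operatorname{rank}(A)})$ linear systems per bit of accuracy. Such a reduction is most useful when the systems are cheap. The standard setting for this is a *two-sparse* matrix $A$, one with at most two nonzero entries in each row. The constraints then form a graph, and Laplacian solvers can be applied to the linear systems [8]. What separates the resulting algorithms from linear time is the square root in the iteration count.

Chen, Kyng, Liu, Peng, Probst Gutenberg and Sachdeva [5] removed this factor for incidence matrices, in which the two entries of a row are $1$ and $-1$. Arbitrary entries correspond to *generalized* flows, where each arc multiplies the flow on it by a gain. To our knowledge, the best bound for these on sparse graphs has remained $m^{3/2}$ since 2008.

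In this paper we remove the square root for every two-sparse matrix, and for the nonlinear problems with the same structure. Write $L=\log(mU/\epsilon)$. We prove the following.

* **Linear programs.** A two-sparse linear program reduces to $O(L^3)$ ordinary minimum cost flow problems with $O(m)$ arcs. It can therefore be solved in time $m^{1+o(1)}L^{O(1)}$ (Theorem 19), and so can minimum cost generalized flow (Theorem 20).
* **Convex programs.** A sum of $m$ Lipschitz convex terms, each either a function of two variables or a submodular function of at most $k$ variables, can be minimized over a box in time $m^{1+o(1)}(kL)^{O(1)}$ (Theorem 18). We assume no smoothness, no strong convexity and no barrier.
* **Depth.** If $U$ and $1/\epsilon$ are polynomially bounded, the two linear problems can be solved in polylogarithmic depth (Corollary 21).
* **Rank.** If $A$ is given as a two-sparse matrix plus a matrix of rank $r$, then (1.1) can be solved in time $m^{1+o(1)}(rL)^{O(1)}$ (Corollary 22).

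These classes contain discounted deterministic Markov decision processes, two-sparse $\ell_1$ regression, and the duals of flow problems with concave gains and convex costs.

Two variables per constraint is a natural boundary. Introducing partial sums turns any linear program into one with three variables per constraint and $O(\operatorname{nnz}(A))$ constraints. We do not improve the running time for that general case. Our dependence on $L$ is also polynomial rather than linear, so we do not improve on exact algorithms when an exact solution needs about $n$ bits.

### 1.1 Previous Work

Goldberg, Plotkin and Tardos [10] gave the first polynomial combinatorial algorithms for generalized maximum flow. One of them, like the later algorithms of Tardos and Wayne [20], calls an ordinary flow routine, but the bounds on the number of calls are polynomial in the size of the graph. Wayne [23] treated the minimum cost problem and Végh [22] treated concave gains. Hochbaum and Naor [13] decide feasibility of two-sparse systems in $O(mn^2\log m)$ operations. Dadush, Koh, Natura, Olver and Végh [7] optimize over them in strongly polynomial time.

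The fastest algorithms with polylogarithmic dependence on the accuracy have been interior point methods. The table omits factors $L^{O(1)}$.

| Year | Authors | Time | Problem |
|---|---|---|---|
| 2008 | Daitch and Spielman [8] | $m^{3/2}$ | Lossy generalized flow |
| 2013 | Lee and Sidford [16, 17] | $m\sqrt n$ | Lossy generalized flow |
| 2022 | Chen et al. [5] | $m^{1+o(1)}$ | Flow without gains, convex arc costs |
| 2025 | Jiang, Kapralov, Li and Sidford [15] | $m+n^{3/2}$ | Generalized flow |
| 2026 | This paper | $m^{1+o(1)}$ | Two-sparse linear and convex programs |

The fast algorithms for general matrices [4, 6] take at least quadratic time on these instances. Liu, Sidford and Tu [18] recently showed that one particular pairwise problem, symmetric $M$-matrix scaling, needs only polylogarithmically many Laplacian solves. A December 2026 preprint [24] also concerns two-sparse finite sums; we have not been able to compare its statements with ours.

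Several of our tools come from earlier work. The lattice property of monotone systems is classical [13, 21], as is rescaling by vertex labels [10]. The sign-removing transformation of Section 5.1 is the one used in [12]. Successive piecewise linear approximation is standard in separable convex optimization [14]. The dual iteration of Section 6 follows Axiotis, Karczmarz, Mukherjee, Sankowski and Vladu [1], who reduced sums of submodular *set* functions to maximum flow. Lemma 15 is a continuous analogue of the approximation of such functions by directed cuts [9].

The main new ingredients are the envelope construction of Section 4 and the lower model of Lemma 16.

### 1.2 Our Approach

After a standard transformation, every constraint has the form $\alpha x_u-\beta x_v\ge b$ with $\alpha,\beta\ge0$. Let $x$ be feasible, and let $s$ be its slack in such a constraint. We look for a step of the form $\Delta_v=\lambda_vy_v$, where $\lambda\ge0$ is a vector of scales and $y$ is bounded. With $p=\alpha\lambda_u$ and $q=\beta\lambda_v$, the constraint becomes

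$$q(y_v-y_u)\le (p-q)y_u+s. \tag{1.2}$$

If $|p-q|$ is comparable to the available slack, we can replace the right side by a constant and lose only a constant factor. What remains is a system of difference constraints, which is dual to an ordinary flow problem.

The difficulty is to find the scales. They must be large enough to contain a good step, and they must be compatible with every constraint. We look for a vector $\lambda$ that is a nearly feasible step, has almost no cost, and lies above a step as good as the best upward step. We call it an *envelope*.

We begin with a very large $\lambda$ and repeatedly shrink its coordinates by factors in $[\frac12,1]$, chosen to minimize its cost. Each round at least halves the cost. An exchange argument shows that truncating the unknown optimal step to the new envelope does not make that step worse. The shrinking problem has homogeneous constraints, and for such problems the current iterate is itself a valid vector of scales. This gives three nested loops of $O(L)$ iterations each.

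We handle nonlinear terms in two stages. Terms built from a univariate convex function are approximated from above, by interpolation at dyadic distances from the current point. General terms are approximated from below by terms of that kind, using dyadic slopes measured from the current dual solution.

### 1.3 Geometric Interpretation of the Envelope

A Newton step replaces the feasible region by an ellipsoid. The weights of [16] choose a nearly best ellipsoid, but even the best one loses a power of the dimension. We replace the region by a rescaled polytope of difference constraints. Such polytopes can have the same kind of corners as the feasible region, and we lose only a constant factor in the objective. The envelope plays the role of the weights, except that it scales the variables rather than the constraints.

### 1.4 Overview

Sections 2 and 3 give notation and tools. Section 4 solves monotone programs. Section 5 removes the sign restriction and admits simple nonlinear terms. Section 6 treats general terms. Section 7 proves the main theorems.

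## 2 Notation

**Vectors.** We write $x\circ y$, $x\vee y$ and $x\wedge y$ for the coordinatewise product, maximum and minimum, and $x_+=x\vee0$. Inequalities between vectors are coordinatewise. Note that $x\vee y+x\wedge y=x+y$.

**Parameters.** In each theorem, $n$ is the number of variables and $m$ is the number of constraints or terms. We assume $m\ge n\ge2$, $U\ge2$ and $0<\epsilon\le\frac12$, and we set $L=\log(mU/\epsilon)$. Input numbers are rationals with $O(L)$ bits.

**Approximation.** An *$\eta$-minimizer* is a feasible point whose value exceeds the minimum by at most $\eta$. An *evaluation oracle* returns the value of a function at a rational point to any requested absolute error. We only request errors $2^{-L^{O(1)}}$, or $2^{-(kL)^{O(1)}}$ for terms in $k$ variables. An oracle call counts as one operation.

## 3 Preliminaries

### 3.1 Flows and Potentials

A *flow call* computes an exact minimum cost flow and the distances from one vertex in its residual graph.

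**Fact 1** ([3, 5] for the flow, [2] for the distances). *A flow call with $N$ arcs and integer data of absolute value at most $2^L$, where $L\ge\log N$, takes expected time $N^{1+o(1)}L^{O(1)}$.*

The flow algorithm of [3] is deterministic, and the shortest path algorithm of [2] is Las Vegas. Our sequential algorithms use no other randomness. We access flows only through the next lemma.

**Lemma 2 (Difference Constraints).** *Let $E$ be a set of arcs on $[n]$ with lengths $d_e\ge0$, and let $-\mathbf 1\le l\le0\le r\le\mathbf 1$. Let $\|g\|_1\le W$, where $W\ge2$, and let $0<\eta\le\frac12$. One flow call with $|E|+2n$ arcs yields an $\eta$-minimizer of $g^Ty$ over*

$$\{y:\ l\le y\le r,\quad y_v-y_u\le d_e\ \text{ for all } e=(u,v)\in E\}.$$

*The data of the call have $O(\log(nW/\eta))$ bits. The output consists of dyadic rationals of the same length.*

*Proof.* Lengths above 2 may be replaced by 2. Add a vertex $0$ with $y_0=0$. Express the bounds by arcs $(0,v)$ of length $r_v$ and arcs $(v,0)$ of length $-l_v$. Let $\delta$ be the largest power of two with $n\delta(W+2)\le\eta$, and round every length down to a multiple of $\delta$. This can only shrink the feasible set.

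Let $y$ be feasible before rounding. Put $y'_v=\min_u(y_u+\operatorname{dist}(u,v))$, with distances taken after rounding. Then $y'$ satisfies the rounded constraints. A simple path has at most $n$ arcs, so $y_v-n\delta\le y'_v\le y_v$. Hence $y'-y'_0\mathbf 1$ is feasible after rounding and is within $n\delta$ of $y$ in every coordinate. The minimum therefore rises by at most $n\delta W$. Rounding $g$ to multiples of $\delta$ loses at most $2n\delta$ more.

Set $g_0=-\sum_vg_v$. The rounded problem is dual to the uncapacitated minimum cost flow problem with supplies $g$ and costs $d$. Its data become integral after division by $\delta$. Since the costs are nonnegative, we may impose capacities equal to the total supply. By complementary slackness, the distances from vertex $0$ in the uncapacitated residual graph of an optimal flow form an optimal $y$. ∎

### 3.2 Convex Minimization

The next fact follows from the equivalence of weak membership and weak optimization for centered convex bodies [11, Chapter 4], applied to a truncated epigraph.

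**Fact 3.** *Let $f$ be convex, $U$-Lipschitz and bounded by $U$ on $[-1,1]^k$. Given an evaluation oracle for $f$, an $\eta$-minimizer can be found deterministically in time polynomial in $k$ and $\log(U/\eta)$.*

We recover dual solutions by regularizing them.

**Lemma 4 (Recovering Multipliers).** *Let $Z$ and $Y$ be compact convex sets. Let $\mathcal L(z,y)$ be continuous, convex in $z$ and $\delta$-strongly concave in $y$. Let $H(z)=\max_y\mathcal L(z,y)$, attained at $y(z)$, and let $y^*$ maximize $\min_z\mathcal L(z,y)$. If $z$ is an $\eta$-minimizer of $H$, then*

$$\|y(z)-y^*\|_2^2\le2\eta/\delta.$$

*Proof.* The minimax theorem and strong concavity give

$$\min H\le\mathcal L(z,y^*)\le H(z)-\tfrac\delta2\|y(z)-y^*\|_2^2.\qquad∎$$

## 4 Envelope Finding

This section contains the core of the reduction. We define monotone programs (Section 4.1) and solve a homogeneous special case (Section 4.2). We then use that case to compute envelopes (Section 4.3), and use envelopes to reduce the error by a constant factor (Section 4.4).

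### 4.1 Monotone Programs

**Definition 5 (Monotone Program).** A *monotone program* asks to minimize $c^Tx$ over

$$P=\{x:\ x^{\rm bot}\le x\le x^{\rm top},\quad (Ax)_e:=\alpha_ex_u-\beta_ex_v\ge b_e\ \text{ for all } e=(u,v)\in E\},$$

where $\alpha_e,\beta_e\ge0$ and both corners $x^{\rm bot}$ and $x^{\rm top}$ belong to $P$.

The requirement on the corners will hold automatically for the programs built in Section 5.1.

**Lemma 6 (Lattice Property).** *If $x,x'\in P$, then $x\vee x'\in P$ and $x\wedge x'\in P$.*

*Proof.* Fix $e=(u,v)$. One of the two points agrees with $x\vee x'$ at $v$ and is no larger at $u$. One of them agrees with $x\wedge x'$ at $u$ and is no smaller at $v$. In each case, the constraint at that point implies the required constraint. ∎

### 4.2 Ratio Constraints

**Lemma 7 (Ratio Constraints).** *Let $\kappa_e\ge1$ for $e\in E$, and let $g,W,\eta$ be as in Lemma 2. With $O(\log(W/\eta))$ applications of Lemma 2 we can find an $\eta$-minimizer of $g^Tz$ over*

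$$R=\{z\in[\tfrac12,1]^n:\ z_v\le\kappa_ez_u\ \text{ for all } e=(u,v)\in E\}.$$

*Proof.* Start from $z=\mathbf 1\in R$. Given $z\in R$, put $\rho_e=\kappa_ez_u/z_v\ge1$. The point $z\circ(\mathbf 1+y)$ lies in $R$ if and only if

$$\frac1{2z_v}-1\le y_v\le\frac1{z_v}-1\qquad\text{and}\qquad y_v-y_u\le(\rho_e-1)(1+y_u) \tag{4.1}$$

for all vertices and arcs. The bounds on $y$ imply $\frac12\le1+y_u\le2$.

Let $D$ be the set with the same bounds on $y$ and with the constraints $y_v-y_u\le(\rho_e-1)/2$. Every point of $D$ satisfies (4.1). Conversely, if $y$ satisfies (4.1), then $y/4\in D$.

Use Lemma 2 to find an $\eta/8$-minimizer $y$ of $(g\circ z)^Ty$ over $D$, and replace $z$ by $z\circ(\mathbf 1+y)$. If the error of $z$ was $G$, it is now at most $\frac34G+\eta/8$. The initial error is at most $W$, and the claim follows. ∎

### 4.3 Computing an Envelope

Fix a monotone program, an optimal solution $x^*$ and a current point $x\in P$. Let $W\ge2$ be an upper bound on $\sum_v|c_v|(x^{\rm top}_v-x^{\rm bot}_v)$. Put

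$$s=Ax-b\ge0,\qquad \Delta^*=(x^*-x)_+.$$

By Lemma 6 we have $x+\Delta^*\in P$, and so

$$A\Delta^*\ge-s,\qquad 0\le\Delta^*\le x^{\rm top}-x. \tag{4.2}$$

The vector $\Delta^*$ appears only in the analysis. For a vector $\lambda\ge0$ and an arc $e=(u,v)$, we abbreviate

$$p_e=\alpha_e\lambda_u,\qquad q_e=\beta_e\lambda_v,$$

so that $(A\lambda)_e=p_e-q_e$.

> **$\lambda=\texttt{envelope}(x,\eta)$**
>
> 1. Set $\lambda=x^{\rm top}-x$ and $K=\lceil\log_2(W/\eta)\rceil$.
> 2. Repeat $K$ times:
>    * Let $R(\lambda)=\{z\in[\frac12,1]^n:\ q_ez_v\le(p_e+2s_e)z_u\text{ for all }e=(u,v)\}$.
>    * Find an $\eta$-minimizer $z$ of $(c\circ\lambda)^Tz$ over $R(\lambda)$, using Lemma 7.
>    * Set $\lambda:=\lambda\circ z$.
> 3. Output $\lambda$.

For the analysis we describe the truncation $\lambda\wedge\Delta^*$ in relative terms. Define $t=t(\lambda)\in[0,1]^n$ by $t_v=\min\{1,\Delta^*_v/\lambda_v\}$, with $t_v=1$ when $\lambda_v=0$. Then $\lambda\circ t=\lambda\wedge\Delta^*$. Moreover, every arc $e=(u,v)$ satisfies

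$$t_u=1\qquad\text{or}\qquad q_et_v\le p_et_u+s_e. \tag{4.3}$$

Indeed, if $t_u<1$, then $p_et_u=\alpha_e\Delta^*_u$. We always have $q_et_v\le\beta_e\Delta^*_v$, so the inequality follows from (4.2).

Property (4.3) holds with the original slack $s$ for every $\lambda$. This is why constant-factor losses do not accumulate over the $K$ rounds.

**Lemma 8 (Properties of the Envelope).** *Each use of Lemma 7 in* $\texttt{envelope}$ *is valid, and the output satisfies*

1. $0\le\lambda\le x^{\rm top}-x$ *and* $A\lambda\ge-2s$;
2. $c^T\lambda\le3\eta$;
3. $c^T(\lambda\wedge\Delta^*)\le c^T\Delta^*+K\eta$.

*Proof.* We first show that (1) is an invariant. It holds initially because $x^{\rm top}\in P$.

Suppose it holds for $\lambda$, so that $q_e\le p_e+2s_e$. A constraint of $R(\lambda)$ is then vacuous if $q_e=0$, and otherwise has ratio $\kappa_e=(p_e+2s_e)/q_e\ge1$. Thus Lemma 7 applies. The next iterate $\lambda'=\lambda\circ z$ satisfies $0\le\lambda'\le\lambda$ and

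$$(A\lambda')_e=p_ez_u-q_ez_v\ge-2s_ez_u\ge-2s_e.$$

This proves (1).

The constant vector $\frac12\mathbf 1$ belongs to $R(\lambda)$, so $c^T\lambda'\le\frac12c^T\lambda+\eta$. After $K$ rounds the cost is at most $2^{-K}W+2\eta\le3\eta$. This proves (2).

For (3), let $t=t(\lambda)$ and $w=z\vee t\in[\frac12,1]^n$. We claim that $w\in R(\lambda)$. For an arc $e=(u,v)$ there are three cases.

* If $w_v=z_v$, then $q_ew_v\le(p_e+2s_e)z_u\le(p_e+2s_e)w_u$.
* If $w_v=t_v$ and $t_u=1$, then $w_u=1$ and $q_ew_v\le q_e\le(p_e+2s_e)w_u$.
* If $w_v=t_v$ and $t_u<1$, then (4.3) and $w_u\ge\frac12$ give $q_ew_v\le p_et_u+s_e\le(p_e+2s_e)w_u$.

This proves the claim. With $g=c\circ\lambda$, the choice of $z$ now gives $g^Tz\le g^Tw+\eta$. Since $z\wedge t=z+t-w$, we obtain

$$g^T(z\wedge t)\le g^Tt+\eta.$$

We have $\lambda\circ(z\wedge t)=\lambda'\wedge\Delta^*$, so this inequality says that

$$c^T(\lambda'\wedge\Delta^*)\le c^T(\lambda\wedge\Delta^*)+\eta.$$

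Initially $\lambda\wedge\Delta^*=\Delta^*$, by (4.2). Summing over the rounds proves (3). ∎

### 4.4 Improvement Steps

An envelope may have $p_e-q_e$ much larger than $s_e$, so we cannot yet use (1.2) directly. But the envelope has almost no cost. We can therefore add it to the step, which creates the missing slack.

> **$x^{(\rm new)}=\texttt{stepUp}(x,\eta)$**
>
> 1. Let $\lambda=\texttt{envelope}(x,\eta)$.
> 2. Let $D(\lambda)=\{y\in[0,1]^n:\ q_e(y_v-y_u)\le p_e-q_e+3s_e\text{ for all }e=(u,v)\}$.
> 3. Find an $\eta$-minimizer $y$ of $(c\circ\lambda)^Ty$ over $D(\lambda)$, using Lemma 2.
> 4. Output $x+\frac18\lambda\circ(\mathbf 1+y)$.

**Lemma 9 (Progress of a Step).** *The output of* $\texttt{stepUp}$ *belongs to $P$ and satisfies*

$$c^Tx^{(\rm new)}\le c^Tx+\tfrac18c^T\Delta^*+\tfrac18(K+4)\eta.$$

*Proof.* By Lemma 8(1) we have $p_e-q_e+2s_e\ge0$. The right sides in $D(\lambda)$ are therefore nonnegative, and Lemma 2 applies after we discard the arcs with $q_e=0$.

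Let $\Delta=\frac18\lambda\circ(\mathbf 1+y)$. Then $0\le\Delta\le x^{\rm top}-x$, and

$$8(A\Delta)_e=(p_e-q_e)(1+y_u)-q_e(y_v-y_u)\ge(p_e-q_e)y_u-3s_e\ge-5s_e.$$

Hence $x+\Delta\in P$.

Next we check that $t=t(\lambda)$ belongs to $D(\lambda)$. If $t_u=1$, then $q_e(t_v-t_u)\le0$. Otherwise (4.3) gives

$$q_e(t_v-t_u)\le(p_e-q_e)t_u+s_e\le(p_e-q_e+2s_e)t_u+s_e\le p_e-q_e+3s_e.$$

By the choice of $y$ and parts (2) and (3) of Lemma 8,

$$8c^T\Delta\le c^T\lambda+c^T(\lambda\wedge\Delta^*)+\eta\le c^T\Delta^*+(K+4)\eta.\qquad∎$$

The substitution $x\mapsto-x$ turns a monotone program into another one, with its arcs reversed and its corners exchanged. Let $\texttt{stepDown}$ denote $\texttt{stepUp}$ applied after this substitution.

**Theorem 10 (Monotone Programs).** *Consider a monotone program with $m$ constraints whose data are $O(L)$-bit dyadic rationals bounded by $U$. An $\epsilon$-minimizer can be found with $O(L^3)$ flow calls, each with $O(m)$ arcs and $O(L)$-bit data. The additional work is $mL^{O(1)}$ and the additional depth is $L^{O(1)}$.*

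*Proof.* Take $W=2nU^2$. Choose $\eta=2^{-O(L)}$ such that $2(K+4)\eta\le\epsilon/2$. Start at $x^{\rm bot}$. In each iteration, run both $\texttt{stepUp}$ and $\texttt{stepDown}$, and keep the result of smaller cost.

Let $G=c^Tx-c^Tx^*$. Since

$$c^T(x^*-x)_+-c^T(x-x^*)_+=-G,$$

one of the two summands is at most $-G/2$. By Lemma 9, the next error is at most $\frac{15}{16}G+\frac18(K+4)\eta$. Hence $O(L)$ iterations suffice. Each iteration uses Lemma 7 $O(L)$ times, and each such use makes $O(L)$ flow calls. Every objective passed to Lemma 2 has $\ell_1$ norm at most $W$.

Outside the flow calls we use exact arithmetic. The iterates are dyadic, and each application of Lemma 2 lengthens them by $O(L)$ bits. Thus all numbers have $O(L^4)$ bits. All operations are sums, or act separately on each vertex or arc. This gives the bounds on work and depth. ∎

## 5 Arbitrary Signs and Simple Nonlinear Terms

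From here on we minimize functions over the cube $[-1,1]^n$. Constraints will be expressed by penalties.

### 5.1 Sums of Maxima

A *max-sum function* with $m$ pieces has the form

$$F(x)=\sum_i\max_{j\in J_i}\,(a_jx_{v(j)}+b_j),$$

where the sets $J_i$ partition $[m]$. Linear functions have this form. So do two-variable hinges with coefficients of any signs, because

$$(\alpha x_u+\beta x_v+b)_+=\max\{\alpha x_u+b,\,-\beta x_v\}+\beta x_v. \tag{5.1}$$

**Theorem 11 (Max-Sum Functions).** *If $|a_j|,|b_j|\le U$, then an $\epsilon$-minimizer of $F$ over $[-1,1]^n$ can be found within the bounds of Theorem 10.*

*Proof.* Round the coefficients to $O(L)$-bit dyadic rationals, changing $F$ by at most $\epsilon/4$. It then suffices to minimize to accuracy $\epsilon/2$.

Give each variable $x_v$ a partner $\bar x_v\in[-1,1]$. Let $(\xi_j,\bar\xi_j)$ stand for $(x_{v(j)},\bar x_{v(j)})$ if $a_j\ge0$, and for $(\bar x_{v(j)},x_{v(j)})$ otherwise. Consider minimizing $\frac12\sum_i(w_i-\bar w_i)$ subject to

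$$w_i-|a_j|\xi_j\ge b_j,\qquad |a_j|\bar\xi_j-\bar w_i\ge b_j\qquad(j\in J_i). \tag{5.2}$$

For given $(x,\bar x)$, the best values of the new variables are

$$w_i=\max_{j\in J_i}(|a_j|\xi_j+b_j),\qquad \bar w_i=\min_{j\in J_i}(|a_j|\bar\xi_j-b_j).$$

Both are nondecreasing in $(x,\bar x)$. Define the bottom corner by taking these values at $(x,\bar x)=-\mathbf 1$, and the top corner by taking them at $(x,\bar x)=\mathbf 1$. The corners are feasible, and the best values always lie between them. We have thus obtained a monotone program.

Taking $\bar x=-x$ with the best values of $w$ and $\bar w$ gives objective value $F(x)$. Conversely, averaging the two inequalities in (5.2) shows that every feasible point has objective value at least $F((x-\bar x)/2)$. So we apply Theorem 10 and output $(x-\bar x)/2$. ∎

### 5.2 Upper Models

A *simple term* has one of the two forms

$$\psi(\alpha x_u+\beta x_v)\qquad\text{or}\qquad\big(ax_v+\psi(x_u)\big)_+.$$

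Here $|\alpha|+|\beta|\le1$ and $|a|\le U$. The function $\psi:[-1,1]\to[-U,U]$ is convex, $U$-Lipschitz and given by an evaluation oracle.

**Lemma 12 (Dyadic Interpolation).** *Let $t_0\in[-1,1]$ and let $\delta\le\frac12$ be a power of two. With $O(\log(1/\delta))$ evaluations we can build a convex piecewise linear function $\hat\psi\ge\psi$ such that*

$$\hat\psi\Big(\frac{t_0+t}2\Big)\le\frac{\psi(t_0)+\psi(t)}2+3U\delta\qquad\text{for all }t\in[-1,1].$$

*The function $\hat\psi$ is $(U+1)$-Lipschitz and has $O(\log(1/\delta))$ pieces.*

*Proof.* Suppose first that $t_0$ is a multiple of $\delta$. Take as nodes $t_0$, the endpoints $\pm1$, and the points $t_0\pm2^j\delta$, $j\ge0$, that lie in $[-1,1]$. At each node compute a value between $\psi$ and $\psi+\delta$. Let $\hat\psi$ be the lower convex hull of these data. Then $\hat\psi\ge\psi$ by convexity. Distinct nodes are at least $\delta$ apart, so all slopes are at most $U+1$ in absolute value.

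If $|t-t_0|\ge\delta$, some node $t'$ lies between the midpoint $(t_0+t)/2$ and $t$. At the midpoint, $\hat\psi$ is at most $\delta$ above the chord of $\psi$ from $t_0$ to $t'$. That chord lies below the chord from $t_0$ to $t$. So the inequality holds with error $\delta$. If $|t-t_0|<\delta$, the Lipschitz bounds give it with error $(U+\frac32)\delta$.

For general $t_0$, use the nearest multiple of $\delta$. This adds at most $(2U+1)\delta/4$ to the error. The total is at most $3U\delta$, since $U\ge2$. ∎

**Theorem 13 (Simple Terms).** *An $\epsilon$-minimizer over $[-1,1]^n$ of a sum $F$ of $m$ simple terms can be found with $O(L^4)$ flow calls, each with $O(mL)$ arcs and $O(L)$-bit data. The additional work is $mL^{O(1)}$ and the additional depth is $L^{O(1)}$.*

*Proof.* Given a point $x$, apply Lemma 12 to each term, with $t_0$ equal to the argument of its $\psi$ at $x$. Replacing each $\psi$ by $\hat\psi$ gives a function $\hat F\ge F$.

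The function $\hat F$ is a max-sum function with $O(m\log(1/\delta))$ pieces and coefficients $O(U)$. For a term of the first form, write $\hat\psi$ as an affine function plus a sum of hinges, and use (5.1). A term of the second form equals $ax_v+\max\{-ax_v,\hat\psi(x_u)\}$, and $\hat\psi$ is the maximum of its affine pieces.

Let $x^*$ minimize $F$. Lemma 12 and the convexity of $(\cdot)_+$ give

$$\hat F\Big(\frac{x+x^*}2\Big)\le\frac{F(x)+F(x^*)}2+3mU\delta.$$

Use Theorem 11 to find a $\delta$-minimizer $x'$ of $\hat F$. Then

$$F(x')-F(x^*)\le\tfrac12\big(F(x)-F(x^*)\big)+4mU\delta.$$

Let $\delta$ be the largest power of two that is at most $\epsilon/(16mU)$, and repeat $O(L)$ times. ∎

## 6 Pairwise Lower Models Suffice

For general terms we maintain an affine lower bound on each term. To improve these bounds, it is enough to approximate the nonnegative remainders within a multiplicative factor. Section 6.1 builds such approximations from simple terms, and Section 6.2 analyzes the resulting iteration.

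**Definition 14 (Admissible Term).** A function $f:[-1,1]^k\to[-U,U]$, with $k\ge2$, is *admissible* if it is convex, is $U$-Lipschitz in the $\ell_1$ norm, and satisfies one of the following:

* $k=2$;
* $f$ is *submodular*, meaning that $f(p\vee p')+f(p\wedge p')\le f(p)+f(p')$ for all $p,p'$.

We regard a univariate function as a function of two variables. Twice differentiable functions whose Hessians have nonpositive off-diagonal entries are submodular. So are the Lovász extensions of submodular set functions.

### 6.1 The Lower Model

Fix an admissible $f$ on $Q=[-1,1]^k$ and a vector $y$ with $\|y\|_\infty\le U$. Let $\ell$ be the largest affine function with gradient $y$ that lies below $f$ on $Q$. Put $h=f-\ell$.

The function $h$ is convex, has minimum $0$, and is $2U$-Lipschitz in the $\ell_1$ norm. It is submodular whenever $f$ is. For $u\ne v$ define the convex function

$$h_{uv}(p_u,p_v)=\min\{h(p'):\ p'\in Q,\ p'_u=p_u,\ p'_v=p_v\}.$$

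**Lemma 15 (Reduction to Pairs).** *For all $p\in Q$ we have $h(p)\le\sum_{u\ne v}h_{uv}(p_u,p_v)$, where the sum is over ordered pairs.*

*Proof.* This is immediate for $k=2$. Otherwise $h$ is submodular and nonnegative. Hence its value at the maximum of two points, or at their minimum, is at most the sum of its values at those points.

Let $p^{uv}$ attain $h_{uv}(p_u,p_v)$. The point $\bigvee_{v\ne u}p^{uv}$ is at least $p$, and it agrees with $p$ in coordinate $u$. Therefore

$$p=\bigwedge_u\bigvee_{v\ne u}p^{uv},$$

and so $h(p)\le\sum_{u\ne v}h(p^{uv})$. ∎

For a power of two $\delta\le\frac12$, let

$$\mathcal S=\{0\}\cup\{\pm2^j\delta:\ j\ge0,\ 2^j\delta\le2U\}.$$

For $u\ne v$ and $a\in\mathcal S$, define

$$\psi_{uva}(t)=\min\{h(p)-ap_v:\ p\in Q,\ p_u=t\}.$$

This function is convex, $2U$-Lipschitz and bounded by $O(kU)$. Fact 3 lets us approximate the constant term of $\ell$, and hence evaluate $\psi_{uva}$, to any desired accuracy. Our model of $h$ is the average

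$$\hat h(p)=\frac1{k(k-1)|\mathcal S|}\sum_{u\ne v}\sum_{a\in\mathcal S}\big(ap_v+\psi_{uva}(p_u)\big)_+.$$

It is a sum of simple terms.

**Lemma 16 (Quality of the Model).** *Let $\theta=1/(2k^2|\mathcal S|)$. Then $\theta h-2\delta\le\hat h\le h$ on $Q$.*

*Proof.* By definition, $ap_v+\psi_{uva}(p_u)\le h(p)$. Since $h\ge0$, the upper bound follows.

For the lower bound, fix $p$ and $u\ne v$, and put $\chi(r)=h_{uv}(p_u,r)$. This function is convex, nonnegative and $2U$-Lipschitz on $[-1,1]$. It satisfies

$$\psi_{uva}(p_u)=\min_r(\chi(r)-ar).$$

Let $a^*$ be a subgradient of $\chi$ at $p_v$ with $|a^*|\le2U$.

If $|a^*|<\delta$, then $\psi_{uv0}(p_u)\ge\chi(p_v)-2\delta$. Otherwise there is $\sigma\in[\frac12,1]$ such that $a=\sigma a^*\in\mathcal S$. For every $r$, nonnegativity and convexity give

$$\chi(r)\ge\sigma\chi(r)\ge\sigma\chi(p_v)+a(r-p_v).$$

Hence $ap_v+\psi_{uva}(p_u)\ge\frac12\chi(p_v)$.

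In both cases, the sum over $a\in\mathcal S$ in the definition of $\hat h$ is at least $\frac12h_{uv}(p_u,p_v)-2\delta$. Now sum over the pairs and apply Lemma 15. ∎

### 6.2 Improving the Lower Bound

Let $F(x)=\sum_{e=1}^mf_e(x_e)$, where $x_e$ lists at most $k$ coordinates of $x$ and each $f_e$ is admissible. Let $F^*$ be the minimum of $F$ over $[-1,1]^n$. Let $N\le mk$ be the total number of arguments, and put $\theta=1/(2k^2|\mathcal S|)$.

A dual point $y\in[-U,U]^N$ assigns a gradient $y_e$ to each term. Let $\ell_e$ and $\hat h_e$ be the corresponding functions from Section 6.1, and put $g_e=\ell_e+\hat h_e$. Lemma 16 gives

$$(1-\theta)\ell_e+\theta f_e-2\delta\le g_e\le f_e. \tag{6.1}$$

Give each term a private copy $\xi_e$ of its arguments. All minima below are over cubes. The lower bound certified by $y$ is

$$\mathcal D(y)=\min_x\sum_e\ell_e(x_e)=\min_{x,\xi}\sum_e\big(f_e(\xi_e)+y_e^T(x_e-\xi_e)\big)\le F^*. \tag{6.2}$$

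The second expression shows that $\mathcal D$ is $2$-Lipschitz in the $\ell_1$ norm.

We tie the copies to the original variables using the Huber function

$$\phi(t)=\max_{|r|\le U}\big(rt-\tfrac\delta2r^2\big)\ge U|t|-\tfrac\delta2U^2. \tag{6.3}$$

> **$(x,y^{(\rm new)})=\texttt{dualStep}(y)$**
>
> 1. Form $H(x,\xi)=\sum_eg_e(\xi_e)+\sum_{e,i}\phi(x_{e,i}-\xi_{e,i})$.
> 2. Find a $\delta^3/2$-minimizer $(x,\xi)$ of $H$, using Theorem 13.
> 3. Let $y^{(\rm new)}_{e,i}$ be $(x_{e,i}-\xi_{e,i})/\delta$, clipped to $[-U,U]$.
> 4. Output $x$ and $y^{(\rm new)}$.

Theorem 13 applies because $H$ is, up to an additive constant, a sum of $O(mk^2|\mathcal S|)$ simple terms with bound $O(kU)$.

**Lemma 17 (Progress of a Dual Step).** *Let $G=F^*-\mathcal D(y)$ and $\tau=NU^2\delta$. The output of* $\texttt{dualStep}$ *satisfies*

$$F^*-\mathcal D(y^{(\rm new)})\le(1-\theta)G+4\tau\qquad\text{and}\qquad F(x)-F^*\le\frac{G+3\tau}\theta.$$

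*Proof.* Both $\ell_e$ and $f_e$ are $U$-Lipschitz in the $\ell_1$ norm. By (6.1), for all $(x,\xi)$,

$$g_e(\xi_e)+U\|x_e-\xi_e\|_1\ge(1-\theta)\ell_e(x_e)+\theta f_e(x_e)-2\delta.$$

Summing over $e$ and using (6.2) and (6.3) gives

$$H(x,\xi)\ge(1-\theta)\mathcal D(y)+\theta F(x)-2\tau. \tag{6.4}$$

Also $\min H\le F^*$, because $g_e\le f_e$ and $\phi(0)=0$. Applying (6.4) to the point found in step 2 proves the second claim.

For the first claim, note that $H(x,\xi)$ is the maximum over $r\in[-U,U]^N$ of

$$\mathcal L(x,\xi;r)=\sum_e\big(g_e(\xi_e)+r_e^T(x_e-\xi_e)\big)-\tfrac\delta2\|r\|_2^2,$$

and that step 3 computes the maximizer. Let $r^*$ maximize $\min_{x,\xi}\mathcal L$. Lemma 4 gives $\|y^{(\rm new)}-r^*\|_2\le\delta$. Since $g_e\le f_e$, equation (6.2) and the minimax theorem give

$$\mathcal D(r^*)\ge\min_{x,\xi}\mathcal L(x,\xi;r^*)=\min H.$$

By the Lipschitz bound on $\mathcal D$ and by (6.4),

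$$\mathcal D(y^{(\rm new)})\ge\min H-2N\delta\ge(1-\theta)\mathcal D(y)+\theta F^*-4\tau.\qquad∎$$

## 7 The Algorithm

We now combine the preceding sections. A box whose sides have length $2^{O(L)}$ can be rescaled to the cube. This changes the Lipschitz constants by a factor $2^{O(L)}$, and so changes $L$ by only a constant factor. We do this without further comment.

### 7.1 Solving a Convex Program

**Theorem 18 (Main Result).** *Let $F$ be a sum of $m$ admissible terms, each depending on at most $k$ of the $n$ variables and given by an evaluation oracle. An $\epsilon$-minimizer of $F$ over $[-1,1]^n$ can be computed in expected time*

$$m^{1+o(1)}\big(k\log(mU/\epsilon)\big)^{O(1)}.$$

*The algorithm is a deterministic reduction to $(kL)^{O(1)}$ flow calls.*

*Proof.* We have $1/\theta=O(k^2\log(U/\delta))$ and $k\le n\le m$. So we can choose $\delta=2^{-O(L)}$ with $8\tau/\theta^2\le\epsilon$.

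Start from $y=0$, where $G\le2mU$. By the first bound of Lemma 17, $O(L/\theta)$ calls to $\texttt{dualStep}$ reduce $G$ to at most $5\tau/\theta$. By the second bound, the next call returns $x$ with $F(x)-F^*\le8\tau/\theta^2\le\epsilon$.

Each call applies Theorem 13 to $O(mk^2L)$ simple terms. By Fact 3, each evaluation of a simple term takes time $(kL)^{O(1)}$. Fact 1 then gives the running time. ∎

### 7.2 Solving a Linear Program

**Theorem 19 (Two-Sparse Linear Programs).** *Let $A$ be two-sparse, and let the entries of $A,b,c$ be at most $U$ in absolute value. Suppose that (1.1) has value $\mathrm{OPT}$ and an optimal solution in $[-U,U]^n$. With $O(L^3)$ flow calls on $O(m)$ arcs, and in expected time $m^{1+o(1)}L^{O(1)}$, we can compute $x\in[-U,U]^n$ such that*

$$Ax\ge b-\epsilon\mathbf 1,\qquad c^Tx\le\mathrm{OPT}+\epsilon.$$

*Proof.* Let $M=(2nU^2+1)/\epsilon$. By (5.1), the function

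$$F(x)=c^Tx+M\|(b-Ax)_+\|_1$$

is a max-sum function with $O(m)$ pieces. Its minimum over $[-U,U]^n$ is at most $\mathrm{OPT}$. Theorem 11 therefore yields $x$ with $F(x)\le\mathrm{OPT}+\epsilon$. This gives the bound on the cost. Since $|c^Tx|$ and $|\mathrm{OPT}|$ are at most $nU^2$, it also gives $\|(b-Ax)_+\|_1\le\epsilon$. ∎

Next we solve the dual form. Suppose that row $e=(u,v)$ of $A$ has entry $-1$ at $u$ and entry $\gamma_e>0$ at $v$. Then the following problem is minimum cost generalized flow, with gains $\gamma$, costs $b$, demands $c$ and capacities $\mu$. Gains above one and negative costs are allowed.

**Theorem 20 (Generalized Flow).** *Let $A$ be two-sparse, and let the entries of $A,b,c,\mu$ be at most $U$ in absolute value. Suppose that*

$$\min\{b^Ty:\ A^Ty=c,\ 0\le y\le\mu\}$$

*is feasible, with value $\mathrm{OPT}$. In expected time $m^{1+o(1)}L^{O(1)}$ we can compute $y$ such that*

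$$0\le y\le\mu,\qquad\|A^Ty-c\|_1\le\epsilon,\qquad b^Ty\le\mathrm{OPT}+\epsilon.$$

*Proof.* Let $M=(2mU^2+1)/\epsilon$ and $\Psi(y)=b^Ty+M\|A^Ty-c\|_1$. As in the previous proof, it suffices to find $0\le y\le\mu$ with $\Psi(y)\le\mathrm{OPT}+\epsilon$.

Let $\delta=\epsilon/(mU^2)$. For $x\in[-M,M]^n$ and $0\le y\le\mu$, put

$$\mathcal L(x,y)=x^T(A^Ty-c)-b^Ty-\tfrac\delta2\|y\|_2^2.$$

Then $\min_x\mathcal L(x,y)=-\Psi(y)-\frac\delta2\|y\|_2^2$. The maximizer $y^*$ of this expression satisfies $\Psi(y^*)\le\mathrm{OPT}+\epsilon/2$.

The function $H(x)=\max_y\mathcal L(x,y)$ is $-c^Tx$ plus one explicit convex function of each $(Ax)_e$. It is therefore a sum of simple terms. Use Theorem 13 to find an $\eta$-minimizer $x$ of $H$. The corresponding maximizer $y$ has coordinates $((Ax)_e-b_e)/\delta$, clipped to $[0,\mu_e]$.

Lemma 4 gives $\|y-y^*\|_2^2\le2\eta/\delta$. The function $\Psi$ is $2^{O(L)}$-Lipschitz, so a choice $\eta=2^{-O(L)}$ ensures $\Psi(y)\le\Psi(y^*)+\epsilon/2$. ∎

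### 7.3 Depth and Low Rank Perturbations

**Corollary 21 (Parallel Solver).** *If $U$ and $1/\epsilon$ are at most $m^{O(1)}$, then the outputs of Theorems 19 and 20 can be computed with high probability in polynomial work and depth $\log^{O(1)}m$.*

*Proof.* Here $L=O(\log m)$. By Theorems 11 and 13, the reductions have polylogarithmic depth and make polylogarithmically many flow calls. Each flow problem from Lemma 2 is uncapacitated, with nonnegative costs and polynomially bounded integer data.

To solve such a problem, compute all distances by repeated min-plus squaring, and split the supplies and demands into units. What remains is a minimum weight perfect matching problem of polynomial size with polynomially bounded weights. This problem is in RNC [19].

For each matched supply $u$ and demand $v$, add an arc $(v,u)$ of length $-\operatorname{dist}(u,v)$. Optimality of the matching rules out negative cycles. By complementary slackness, the distances from vertex $0$ in this graph are the optimal potentials needed in Lemma 2. ∎

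**Corollary 22 (Two-Sparse Plus Low Rank).** *Let $A=A_0+BC$, where $A_0$ is two-sparse, $B\in\mathbb R^{m\times r}$, $C\in\mathbb R^{r\times n}$ and $1\le r\le n$. Suppose that these three matrices are given and have entries at most $U$ in absolute value. Under the assumptions of Theorem 19 on $b$, $c$ and the optimal solution, its output can be computed in expected time $m^{1+o(1)}(rL)^{O(1)}$.*

*Proof.* Take $M$ as in Theorem 19, and let $\delta=\epsilon/(nU^2)$. For $x\in[-U,U]^n$ and $\zeta\in[-nU^2,nU^2]^r$, put

$$\Phi(x,\zeta)=c^Tx+M\|(b-A_0x-B\zeta)_+\|_1+\tfrac\delta2\|x\|_2^2.$$

It suffices to minimize $\Phi(x,Cx)$ to within $\epsilon/2$.

The function $\Phi$ is jointly convex. It is $\Lambda$-Lipschitz in $\zeta$ in the $\ell_1$ norm, where $\Lambda=MmU$. Define

$$V(\zeta)=\max_{\|\pi\|_\infty\le\Lambda}\min_x\big[\Phi(x,\zeta)+\pi^T(Cx-\zeta)\big]=\min_x\big[\Phi(x,\zeta)+\Lambda\|Cx-\zeta\|_1\big].$$

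Then $V$ is convex and $\min V\le\min_x\Phi(x,Cx)$. The minimizer $x_\zeta$ of the right side satisfies $\Phi(x_\zeta,Cx_\zeta)\le V(\zeta)$.

For fixed $\zeta$ and $\pi$, the first bracket is a sum of simple terms, so Theorem 13 evaluates its minimum. Applying Fact 3 to $\pi$ evaluates $V$. Applying Fact 3 again, to $\zeta$, minimizes $V$. In total this uses Theorem 13 $(rL)^{O(1)}$ times.

Finally, take a nearly optimal $\zeta$, a nearly optimal $\pi$ for it, and a nearly optimal $x$ for this pair, each to accuracy $\eta$. Lemma 4, applied to the negative of the first bracket, and strong convexity in $x$ give $\|x-x_\zeta\|_2\le2\sqrt{2\eta/\delta}$. All the functions involved are $2^{O(L)}$-Lipschitz, so $\eta=2^{-O(L)}$ suffices. ∎
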